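\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[left=2.3cm,top=3cm,right=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\amin}{\underline{\alpha}}
\newcommand{\amax}{\overline{\alpha}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Leb}{Leb}

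\begin{document}
\title{Hausdorff measure and continuous projections of planar self-affine sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a typical dominated planar self-affine set of dimension $1<s<2$ has positive and finite $s$-dimensional Hausdorff measure, and that each of its orthogonal projections contains an interval. The matrices may be any irreducible dominated tuple with norms less than $1/2$, and typical means Lebesgue almost every translation vector satisfying the strong separation condition. For an open set of matrices, the same holds for every strongly separated translation vector. These results follow from a regularity theorem: the projected measures in the Ledrappier-Young formula have H\"older continuous densities, simultaneously in all directions of the invariant cone.
\end{abstract}

\maketitle

\section{Introduction}

Let $\A=(A_1,\dots,A_N)$, $N\geq2$, be a tuple of invertible $2\times2$ matrices of norm less than one, and let $t=(t_1,\dots,t_N)\in\R^{2N}$. The maps $f_i(x)=A_ix+t_i$ determine a unique non-empty compact set $X=X_t$ with $X=\bigcup_if_i(X)$, the \emph{self-affine set}. We say that $t$ satisfies the \emph{strong separation condition} (SSC) if this union is disjoint. This is an open condition on $t$.

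Write $\Sigma=\{1,\dots,N\}^{\N}$. For a finite word $u=u_1\cdots u_n$, let $|u|=n$, let $[u]\subset\Sigma$ be its cylinder, and put $A_u=A_{u_1}\cdots A_{u_n}$ and $f_u=f_{u_1}\circ\cdots\circ f_{u_n}$. The longest common prefix of $u$ and $v$ is $u\wedge v$. The coding map $\pi_t(\ii)=\lim_nf_{\ii|_n}(0)$ is linear in $t$. We denote the transpose of $A$ by $A^*$ and the singular values of $A_u$ by $\alpha_1(u)\geq\alpha_2(u)$, and we set $\amax=\max_i\alpha_1(i)$ and $\amin=\min_i\alpha_2(i)$. The tuple has \emph{affinity dimension} $s\in(1,2)$ if
\begin{equation}\label{eq:aff}
\lim_{n\to\infty}\frac1n\log\sum_{|u|=n}\alpha_1(u)\alpha_2(u)^{s-1}=0.
\end{equation}
It is \emph{irreducible} if the matrices have no common invariant line, and \emph{dominated} if there are $C\geq1$ and $\lambda<1$ such that $\alpha_2(u)\leq C\lambda^{|u|}\alpha_1(u)$ for all $u$. We always take $\lambda\geq\amax$.

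For a strongly separated self-similar set, Hutchinson's theorem \cite{Hu} says two things: the Hausdorff dimension equals the similarity dimension, and the Hausdorff measure in this dimension is positive and finite. The self-affine version of the first statement is now well understood. Falconer \cite{F} and Solomyak \cite{So} proved that if $\amax<1/2$, then the Hausdorff dimension equals the affinity dimension for almost every $t$. Hueter and Lalley \cite{HL} gave an open set of systems, of dimension less than one, for which the formula always holds. The Ledrappier-Young formula of B\'ar\'any and K\"aenm\"aki \cite{BK}, extended by Feng \cite{Fe}, expresses the dimension of a self-affine measure through the dimensions of its projections. Starting from it, B\'ar\'any, Hochman, and Rapaport \cite{BHR} settled the strongly irreducible planar case under separation, and Li, Pan, and Zhang \cite{LPZ} recently settled the Zariski dense case in every dimension. For overlapping systems, non-linear systems, and projections in all directions, see \cite{HR}, \cite{LPTX}, and \cite{BKK}, respectively.

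Much less is known about the second statement. Peres \cite{P} showed that it fails for Bedford-McMullen carpets with non-uniform fibres. For dominated irreducible systems of dimension less than one, B\'ar\'any, K\"aenm\"aki, and Yu \cite{BKY} characterised positivity of the Hausdorff measure by a projective separation condition, which can fail. In the range $1<s<2$, B\'ar\'any \cite{B} showed, under a separation assumption, that positivity is equivalent to the projections of the K\"aenm\"aki measure \cite{K} having bounded densities in all Furstenberg directions. As far as we know, this condition has not been verified for any irreducible system.

The difficulty is that the projection theorems behind the dimension results do not reach bounded densities. Entropy methods lose a factor $r^{-\eps}$ at scale $r$. Shmerkin's theory \cite{Sh} yields $L^q$ densities with $q<\infty$ in the self-similar setting. The transversality method of Peres and Schlag \cite{PS} gives continuous densities in almost every direction only for measures of dimension greater than two, which excludes every planar measure.

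Our first main result, Theorem~\ref{thm:density}, gives H\"older continuous densities in all directions of the invariant cone, under a hypothesis on the measure that is necessary up to the critical case. The second, Theorem~\ref{thm:measure}, deduces that $0<\HH^s(X)<\infty$. Thus the Falconer-Solomyak theorem holds at the level of Hausdorff measure for all irreducible dominated planar systems with $1<s<2$ and the SSC. We also obtain sharp bounds for slices, interior points in every projection, and the $L^q$-spectrum for all $q>0$. We do not treat non-dominated or overlapping systems, or higher dimensions.

The proof uses neither dimension theorems nor additive combinatorics. Suppose a high-frequency part of a projection is nearly as large at some point as the trivial bound allows. Then, at most stages of the construction, the contributions of the different cylinders are nearly proportional. This is so rigid that it determines the next digits of both the direction and the translation parameter, and a count of digits shows that it almost surely does not happen. Exploiting near equality in the triangle inequality goes back to Dolgopyat \cite{D}, and the counting of digits to Erd\H{o}s \cite{E} and Kahane \cite{Ka}. Tsujii \cite{T} used the variation of stable directions to obtain regular densities. Playing the size of slices against the variation of directions is the source of the dimension increment in \cite{W,LPTX,LPZ}.

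\subsection*{Structure of the paper}
In Section~\ref{sec:results}, we state the main theorems and derive the geometric consequences. Section~\ref{sec:prelim} collects auxiliary estimates. In Section~\ref{sec:coherent}, we introduce coherent states and prove that they are rigid. Section~\ref{sec:proof} contains the proof of Theorem~\ref{thm:density}. It is divided into a lower bound and an upper bound for the total weight of the words along which most states are coherent.

\section{Main results}\label{sec:results}

\subsection{H\"older continuous densities}
From now on, $\A$ is dominated. A \emph{multicone} is a proper subset of $\R\mathbb{P}^1$ which is a finite union of non-degenerate closed intervals. We identify it with the corresponding set of non-zero vectors. We write $a\asymp b$ if $C^{-1}b\leq a\leq Cb$.

\begin{prop}[Bochi and Gourmelon \cite{BG}; see also \cite{BM}]\label{prop:cone}
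There is a multicone $\CC$ such that each $A_i^*\CC$ lies in the interior of $\CC$. Given such a multicone, the closed set $\CC'=\bigcup_i(A_i^*)^{-1}\overline{\R\mathbb{P}^1\setminus\CC}$ is disjoint from $\CC$ and is mapped into itself by each $(A_i^*)^{-1}$. For all words $u$,
\begin{equation}\label{eq:cone}
|A_u^*w|\asymp\alpha_1(u)|w|\quad(w\in\CC),\qquad|(A_u^*)^{-1}\zeta|\asymp\alpha_2(u)^{-1}|\zeta|\quad(\zeta\in\CC').
\end{equation}
\end{prop}

Fix $\CC$. It follows from \eqref{eq:cone} that $\alpha_j(uv)\asymp\alpha_j(u)\alpha_j(v)$, and that $A_u^*\CC$ and $(A_u^*)^{-1}\CC'$ have projective diameter at most $C\lambda^{|u|}$. Let $\vartheta(\ii)$ be a unit vector orthogonal to the line $\bigcap_n(A_{\ii|_n}^*)^{-1}\CC'$. Then $A_i\vartheta(\ii)$ is parallel to $\vartheta(i\ii)$, and $|\la w,\vartheta\ra|\asymp|w|$ for $w\in\CC$.

Let $p_1,\dots,p_N>0$ and $0\leq\kappa<1$. A probability measure $\nu$ on $\Sigma$ is \emph{conformal}, with these parameters, if
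\[
\nu(iE)=p_i\int_E|A_i\vartheta|^\kappa\dd\nu
\]
for all $i$ and all Borel sets $E\subset\Sigma$. For $\kappa=0$ these are the Bernoulli measures, and $\mu=(\pi_t)_*\nu$ is then a self-affine measure. For $w\in\CC$ let $\nu_w=|\la w,\vartheta\ra|^\kappa\nu$. Writing $p_u=p_{u_1}\cdots p_{u_n}$, we have
\begin{equation}\label{eq:conf}
\nu_w(uE)=p_u\,\nu_{A_u^*w}(E),\qquad\nu([u])\asymp p_u\alpha_1(u)^\kappa,\qquad\nu(uE)\asymp\nu([u])\nu(E).
\end{equation}
In particular, $\nu$ is quasi-Bernoulli. We call $\nu$ \emph{supercritical} if, for some $\gamma>0$,
\begin{equation}\label{eq:super}
\nu([u])\leq Ce^{-\gamma|u|}\alpha_1(u)\quad\text{for all }u.
\end{equation}
The weaker bound $\nu([u])\leq C\alpha_1(u)$ is necessary for even one projection of $\mu$ to have bounded density. For $\iota\in\{0,1\}$, we consider the condition that for some $\gamma>0$ and all $n$,
\begin{equation}\tag{F$_\iota$}
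\sup_{w\in\CC}\ \sum_{|u|=n,\ w\in A_u^*\CC}\nu([u])\,\alpha_1(u)^{\iota-1}\leq Ce^{-\gamma n}.
\end{equation}
If the cones $A_i^*\CC$ are pairwise disjoint, then the sum has at most one term, and (F$_0$) follows from \eqref{eq:super}.

\begin{theorem}[Main Theorem]\label{thm:density}
Let $\A$ be dominated and let $\nu$ be a supercritical conformal measure. Consider the following statement: there is a bounded H\"older continuous function $D$ on $\{w\in\CC:|w|=1\}\times\R$ such that, for every $w$, the function $D(w,\cdot)$ is the density of the image of $\nu_w$ under $\ii\mapsto\la w,\pi_t(\ii)\ra$.
\begin{itemize}
\item[(a)] If $\A$ is irreducible and $\amax<1/2$, then the statement holds for Lebesgue almost every $t$ satisfying the SSC.
\item[(b)] If \textup{(F$_0$)} holds, then the statement holds for every $t$ satisfying the SSC.
\end{itemize}
\end{theorem}

For a self-affine measure we have $\nu_w=\nu$, so these are the orthogonal projections of $\mu$ itself. They include all the projections in the Ledrappier-Young formula of \cite{BK}.

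\subsection{Hausdorff measure, slices, and projections}

\begin{theorem}[Main Theorem]\label{thm:measure}
Let $\A$ be dominated, with affinity dimension $1<s<2$. If $\A$ is irreducible and $\amax<1/2$, then the following hold for Lebesgue almost every $t$ satisfying the SSC. If the cones $A_i^*\CC$ are pairwise disjoint, then they hold for every $t$ satisfying the SSC.
\begin{itemize}
\item[(1)] $0<\HH^s(X)<\infty$.
\item[(2)] $\HH^{s-1}(X\cap\{x:\la w,x\ra=y\})$ is bounded uniformly in $w\in\CC$ and $y\in\R$. For each $w\in\CC$, it is positive on an open set of $y$ which contains $\la w,x\ra$ for $\HH^s$-almost every $x\in X$.
\item[(3)] If $\A$ is irreducible, then the orthogonal projection of $X$ onto every line contains an interval.
\end{itemize}
\end{theorem}

\begin{proof}
Let $p_i=|\det A_i|^{s-1}$ and $\kappa=2-s$. The Schauder-Tychonoff theorem gives a probability measure $\nu$ and a number $\varrho>0$ with $\varrho\,\nu(iE)=p_i\int_E|A_i\vartheta|^\kappa\dd\nu$. Then $\varrho^{|u|}\nu([u])\asymp\alpha_1(u)\alpha_2(u)^{s-1}$, so $\varrho=1$ by \eqref{eq:aff}. Thus $\nu$ is conformal and supercritical, and Theorem~\ref{thm:density} applies.

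Put $\mu=(\pi_t)_*\nu$. Every strip of width $r$ with normal in $\CC$ has $\mu$-measure at most $Cr$. By \eqref{eq:cone}, the set $f_u^{-1}B(x,r)$ lies in such a strip of width $Cr/\alpha_1(u)$. Hence
\begin{equation}\label{eq:ball}
\nu\bigl([u]\cap\pi_t^{-1}B(x,r)\bigr)\leq C\nu([u])\,r/\alpha_1(u).
\end{equation}

(1) By the SSC, for every ball $B(x,r)$ there is a word $u$ with $X\cap B(x,r)\subset f_u(X)$ and $\alpha_2(u)\leq Cr$. So \eqref{eq:ball} gives $\mu(B(x,r))\leq Cr^s$, and therefore $\mu\leq C\HH^s|_X$. Covering each $f_{uv}(X)$ by $C\alpha_1(uv)/\alpha_2(uv)$ balls of radius $\alpha_2(uv)$ and letting $|v|\to\infty$, we get $\HH^s(f_uX)\leq C\nu([u])$. Thus $\HH^s|_X\asymp\mu$.

(2) Let $|w|=1$. Consider the minimal words $u$ with $\alpha_1(u)\leq r$ for which $f_u(X)$ meets the line $\{\la w,x\ra=y\}$. These sets lie in a strip of width $Cr$, so $\sum_u\alpha_2(u)^{s-1}\leq Cr^{-1}\sum_u\nu([u])\leq C$. On the line orthogonal to $A_u^*w$, the matrix $A_u$ multiplies lengths by $|\det A_u|/|A_u^*w|\asymp\alpha_2(u)$. So each $f_u(X)$ meets our line in a set of diameter at most $C\alpha_2(u)$, and the upper bound follows.

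For the lower bound, extend $D$ to $\CC\times\R$ homogeneously with degree $\kappa-1$. By \eqref{eq:conf} and continuity, the rule
\[
[u]\mapsto p_uD\bigl(A_u^*w,\,y-\la w,f_u(0)\ra\bigr)
\]
defines a measure of total mass $D(w,y)$ on the codings of the slice. It gives $[u]$ mass at most $C\alpha_2(u)^{s-1}$, and hence gives a ball of radius $r$ mass at most $Cr^{s-1}$. So the slice has $\HH^{s-1}$-measure at least $D(w,y)/C$. The set $\{y:D(w,y)>0\}$ has the required properties.

(3) For $w\in\CC$, the projection contains the non-empty open set $\{D(w,\cdot)>0\}$. For general $w\neq0$, it suffices to find $u$ with $A_u^*w\in\CC$ and to project $f_u(X)$. If there is no such $u$, then $A_u^*w\in\CC'$ for all $u$. So $w$ and all the $A_i^*w$ lie in every $(A_u^*)^{-1}\CC'$. Since these sets shrink, $w$ is a common eigenvector of the $A_i^*$, which contradicts irreducibility.
\end{proof}

The exceptional set of translations need not be empty. Suppose that $k$ of the matrices equal $\mathrm{diag}(a,b)$, where $a>b>0$ and $kb^{s-1}>1$. If the corresponding maps have the same horizontal translation, then some vertical slice has dimension greater than $s-1$, and (2) fails.

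\subsection{A corollary and an example}
Falconer \cite{F2} computed the $L^q$-spectrum of self-affine measures for $1<q\leq2$ and almost every $t$. In our setting the formula holds for all $q>0$, with bounded multiplicative error.

\begin{cor}
Let $\mu$ be a self-affine measure with weights $p_i$, and suppose that the SSC and the conclusion of Theorem~\ref{thm:density} hold. For $q>0$, define $\tau(q)$ by
\[
\lim_{n\to\infty}\frac1n\log\sum_{|u|=n}p_u^q\,\alpha_1(u)^{1-q}\alpha_2(u)^{q-1-\tau(q)}=0.
\]
Then $\sum_Q\mu(Q)^q\asymp r^{\tau(q)}$ for $0<r<1$, where $Q$ runs over the squares of the $r$-grid.
\end{cor}

\begin{proof}
Let $u$ run over the minimal words with $\alpha_2(u)\leq r$. By the SSC, each square meets boundedly many of the sets $f_u(X)$. The measure $(f_u)_*\mu$ charges at most $C\alpha_1(u)/r$ squares, and by \eqref{eq:ball} each has mass at most $Cr/\alpha_1(u)$. Hence $\sum_Q\mu(Q)^q\asymp\sum_up_u^q(\alpha_1(u)/r)^{1-q}$. As in the proof of Theorem~\ref{thm:measure}, there is a probability measure on $\Sigma$ giving $[u]$ mass comparable to $p_u^q\alpha_1(u)^{1-q}\alpha_2(u)^{q-1-\tau(q)}$. The cylinders $[u]$ partition $\Sigma$ and $\alpha_2(u)\asymp r$, so the claim follows.
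\end{proof}

\begin{example}
For $j\in\{-1,0,1\}$, let $A_j=\left(\begin{smallmatrix}2/5&j/10\\0&1/20\end{smallmatrix}\right)$ and $t_j=(x_j,j/2)$ with $x_j\in\R$ arbitrary. Then $0<\HH^s(X)<\infty$ for $s=1+\log(6/5)/\log20$.
\end{example}

Indeed, the second coordinates give the SSC, and $A_j^*$ acts on slopes by $\sigma\mapsto j/4+\sigma/8$. So the cone of slopes $|\sigma|\leq1/3$ has pairwise disjoint images in its interior. These properties persist under perturbation. Theorem~\ref{thm:measure} therefore applies to every nearby system, including the irreducible ones.

\section{Auxiliary estimates}\label{sec:prelim}

In the rest of the paper, $\nu$ is a supercritical conformal measure. We fix an open ball $\TT\subset\R^{2N}$ on whose closure the SSC holds. It suffices to prove Theorem~\ref{thm:density} for $t\in\TT$. Constants denoted by $C$, and those implicit in $\asymp$, depend only on $\A$, $\CC$, $\nu$, and $\TT$.

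\begin{lemma}\label{lem:fibre}
If $\A$ is irreducible, then \textup{(F$_1$)} holds.
\end{lemma}

\begin{proof}
Suppose a line lies in $A_u^*\CC$ for all words $u$. Then it and its image under $A_i^*$ both lie in $A_{ui}^*\CC$ for all $u$, so it is invariant, a contradiction. By compactness, there is $k$ with $\bigcap_{|v|=k}A_v^*\CC=\emptyset$.

Let $\tilde\nu$ be a weak limit of Ces\`aro averages of the shifts of $\nu$. It is shift invariant, and $\tilde\nu([u])\asymp\nu([u])$ by \eqref{eq:conf}. If $w\in A_{vu}^*\CC$, then $w\in A_u^*\CC$ and $(A_u^*)^{-1}w\in A_v^*\CC$. So for each $u$ at least one $v$ of length $k$ is excluded. Since $\sum_{|v|=k}\tilde\nu([vu])=\tilde\nu([u])$ and each term is at least a fixed fraction of the sum, the $\tilde\nu$-measure of the words in (F$_1$) decreases by a fixed factor every $k$ steps.
\end{proof}

Choose a closed disc $B$ such that, for all $t\in\TT$, we have $f_i(B)\subset B$ and $B$ contains the $\amin^{-1}$-neighbourhood of $X_t$. A \emph{state} is a pair $z=(w,y)\in\CC\times\R$. Suppressing $t$, we write
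\[
\Phi_z(\ii)=\la w,\pi_t(\ii)\ra-y,\qquad w_u=A_u^*w,\qquad zu=\bigl(w_u,\,y-\la w,f_u(0)\ra\bigr).
\]
Then $\Phi_{zu}(\ii)=\Phi_z(u\ii)$, and for bounded Borel $F$,
\begin{equation}\label{eq:rec}
\int_{[u]}F(\Phi_z)\dd\nu_w=p_u\int F(\Phi_{zu})\dd\nu_{w_u}.
\end{equation}
We write $u\sim z$ if the line $\{\la w,x\ra=y\}$ meets $f_u(B)$. If $uv\sim z$, then $u\sim z$ and $v\sim zu$. Moreover,
\begin{equation}\label{eq:near}
|\Phi_z|\leq C|w_u|\text{ on }[u]\text{ if }u\sim z,\qquad|\Phi_z|>\amin^{-1}|w_u|\text{ on }[u]\text{ if }u\not\sim z.
\end{equation}
For $\sigma\geq0$, define
\[
W_\sigma(u,w)=p_u\Bigl(\frac{|w_u|}{|w|}\Bigr)^{\kappa-1+\sigma}\asymp\nu([u])\alpha_1(u)^{\sigma-1},\qquad Z_n(t,\sigma)=\sup_z\sum_{|u|=n,\ u\sim z}W_\sigma(u,w).
\]
The weight $W_\sigma$ is a multiplicative cocycle and decreases in $\sigma$. So $Z_n$ is submultiplicative in $n$. By compactness, it is upper semicontinuous in $t$. Thus
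\[
\beta(t)=\inf\{\sigma>0:Z_n(t,\sigma)<1\text{ for some }n\}\in[0,1]
\]
is upper semicontinuous. Finally, let $M(z)=\int(1+\Phi_z^2)^{-1}\dd\nu_w$.

\begin{lemma}\label{lem:beta}
\textup{(1)} If $\sigma>\beta(t_0)$, then there is $C_\sigma$ such that, for all $t$ near $t_0$, we have $\sum_nZ_n(t,\sigma)\leq C_\sigma$ and
\[
\int_{\{|\Phi_z|\geq\varrho\}}(1+\Phi_z^2)^{-1}\dd\nu_w\leq\frac{C_\sigma|w|^{\kappa-1+\sigma}}{1+\varrho}\qquad(|w|\geq1,\ \varrho\geq0).
\]
\textup{(2)} If $\sigma\geq0$ and $\nu(\{|\Phi_z|\leq r\})=O(r^{1-\sigma})$ for $r\leq1$, uniformly over states with $|w|=1$, then $\beta(t)\leq\sigma$.
\end{lemma}

\begin{proof}
(1) For some $n$ we have $Z_n(t,\sigma)\leq1/2$ near $t_0$, so the series is uniformly bounded. Consider the minimal words $u$ with $|w_u|\leq1$. By \eqref{eq:near}, only those with $u\sim z$ meet $\{|\Phi_z|\leq1\}$. Also $\nu_w([u])\asymp p_u\asymp|w|^{\kappa-1+\sigma}W_\sigma(u,w)$. Hence $\nu_w(\{|\Phi_z|\leq1\})=O(|w|^{\kappa-1+\sigma})$ uniformly in $y$, and we sum over unit intervals.

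(2) Let $|w|=1$. The words $u\sim z$ of length $n$ with $2^{-j-1}<|w_u|\leq2^{-j}$ have total $\nu$-measure $O(2^{-j(1-\sigma)})$, by \eqref{eq:near}. They exist only if $2^{-j-1}<\amax^n$. Summing over $j$ gives $Z_n(t,\sigma')\to0$ for every $\sigma'>\sigma$.
\end{proof}

Fix a real even Schwartz function $\psi$ whose Fourier transform is supported in $\{1/2\leq|\xi|\leq2\}$ and satisfies $\sum_{j\in\mathbb{Z}}\widehat\psi(2^{-j}\xi)=1$ for $\xi\neq0$. Let $\|\cdot\|$ and $(\cdot,\cdot)$ be the norm and inner product of the real Hilbert space $L^2(\R,(1+x^2)^{-2}\dd x)$. Write $T_ag=g(\cdot-a)$. Note that $\|T_a\|\leq2(1+a^2)$ and $\|T_a\psi\|\leq C(1+a^2)^{-1}$.

\begin{lemma}\label{lem:band}
Let $g$ be a real Schwartz function with spectrum in $\{1/2\leq|\xi|\leq2\}$. For $|a|\leq1/2$ and $b\in\R$,
\[
|g(0)|\leq C\|g\|,\qquad\|T_ag-g\|\leq C|a|\|g\|,\qquad|a|\|g\|\leq C\|T_ag-bg\|.
\]
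\end{lemma}

\begin{proof}
Let $\chi$ be an even smooth function which equals $1$ on the spectrum and is supported in $\{1/4\leq|\xi|\leq3\}$. The first bound follows from $g=\check\chi*g$ and the Cauchy-Schwarz inequality. By the bound on $\|T_a\|$, a Fourier multiplier supported in $[-3,3]$ has operator norm at most a constant times its $C^4$ norm. Apply this to $\chi(\xi)(e^{-ia\xi}-1)/a$ and $a\chi(\xi)/(e^{-ia\xi}-b)$. The latter denominator has modulus at least $|\sin a\xi|\geq|a|/C$ on the support of $\chi$, and its derivatives are $O(|a|)$. So both multipliers are bounded in $C^4$, uniformly in $a\neq0$ and $b$.
\end{proof}

\section{Coherent states}\label{sec:coherent}

For a state $z$, define the function $G_z=\int T_{\Phi_z(\ii)}\psi\dd\nu_w(\ii)$. If $|w|=1$ and $\Lambda>0$, then $\Lambda^{1-\kappa}G_{\Lambda z}(0)$ is the value at $y$ of the Littlewood-Paley piece of frequency $\Lambda$ of the projection of $\nu_w$. By \eqref{eq:rec},
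\[
G_z=\sum_{|u|=k}p_uG_{zu},\qquad M(z)=\sum_{|u|=k}p_uM(zu),\qquad\|G_z\|\leq CM(z).
\]
Put
\[
S_k(z)=\sum_{|u|=k}p_u\|G_{zu}\|,\qquad H(z)=(1-\lambda)\sum_{k\geq0}\lambda^kS_k(z),\qquad H_k(z)=\sum_{|u|=k}p_uH(zu).
\]
The sequences $S_k(z)$ and $H_k(z)$ increase in $k$, and
\begin{equation}\label{eq:HM}
\|G_z\|\leq H(z)\leq CM(z).
\end{equation}
If $H(z)>0$, the \emph{loss} at $z$ is $\ell(z)=\log(H_1(z)/H(z))\geq0$.

Let $K$ be a large integer and $\eta=(\lambda/N)^{2K}/4$. We call $(t,z)$ \emph{coherent} if $\|G_z\|\geq(1-\eta)H_K(z)>0$. A word $u$ of length $K$ is \emph{heavy} for $z$ if $p_uH(zu)\geq N^{-2K}H(z)$.

\begin{lemma}\label{lem:loss}
There is $\ell_0=\ell_0(K)>0$ such that $(t,z)$ is coherent whenever $\ell(z)\leq\ell_0$.
\end{lemma}

\begin{proof}
Let $d_j=S_{j+1}-S_j\geq0$. Then $H_1-H=(1-\lambda)\sum_j\lambda^jd_j$, and
\[
H_K-S_0=(1-\lambda)\sum_k\lambda^k\sum_{j<k+K}d_j\leq\sum_j\lambda^{j-K}d_j\leq\frac{e^{\ell(z)}-1}{\lambda^K(1-\lambda)}H_K.\qedhere
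\]
\end{proof}

We now compare two pairs $(t,z)$ and $(t',z')$, marking with a prime the objects of the second. Lipschitz constants on $\Sigma$ refer to the metric $\lambda^{|\ii\wedge\jj|}$. Let
\[
\delta=\Phi'_{z'}-\Phi_z,\qquad\rho=\frac{\mathrm{d}\nu_{w'}}{\mathrm{d}\nu_w}=\Bigl|\frac{\la w',\vartheta\ra}{\la w,\vartheta\ra}\Bigr|^\kappa.
\]
The pairs are \emph{close} if $|\delta|\leq1/4$, $1/2\leq\rho\leq2$, $\Lip\delta\leq1$, and $\Lip\rho\leq1$. The line spanned by $\vartheta$ is a Lipschitz function on $\Sigma$, so the conditions on $\rho$ hold as soon as $|w'-w|/|w|$ is small. Fix $\jj\in\Sigma$ once and for all, and write $\delta_u=\delta(u\jj)$ and $\rho_u=\rho(u\jj)$.

\begin{lemma}\label{lem:perturb}
For close pairs and every word $u$,
\[
\|G'_{z'u}-\rho_uT_{\delta_u}G_{zu}\|\leq C\lambda^{|u|}H(zu).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:rec}, $p_uG'_{z'u}=\int_{[u]}\rho\,T_{\Phi_z+\delta}\psi\dd\nu_w$. So $G'_{z'u}$ is the limit of
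\[
g_k=\sum_{|v|=k}p_v\rho_{uv}T_{\delta_{uv}}G_{zuv},
\]
and $g_0=\rho_uT_{\delta_u}G_{zu}$. Since $G_{zuv}=\sum_ip_iG_{zuvi}$, Lemma~\ref{lem:band} gives $\|g_{k+1}-g_k\|\leq C\lambda^{|u|+k}S_{k+1}(zu)$. Now sum over $k$.
\end{proof}

\begin{prop}\label{prop:rigid}
Let $K$ be sufficiently large, and let $(t,z)$ and $(t',z')$ be close and coherent. If $u$ and $v$ are heavy for $z$, then $|\delta_u-\delta_v|\leq C\lambda^K$, where $C$ does not depend on $K$.
\end{prop}

\begin{proof}
Let $h=G_z/\|G_z\|$ and $h'=G'_{z'}/\|G'_{z'}\|$. By coherence,
\[
\sum_{|u|=K}p_u\bigl(H(zu)-(G_{zu},h)\bigr)=H_K(z)-\|G_z\|\leq2\eta H(z),
\]
and all terms are non-negative. Let $u$ be heavy. Then $1-(G_{zu},h)/H(zu)\leq2\eta N^{2K}$, and so $\|G_{zu}/H(zu)-h\|\leq\lambda^K$. By Lemma~\ref{lem:perturb}, the function $g_u=G'_{z'u}/H(zu)$ satisfies
\begin{equation}\label{eq:gu}
\|g_u-\rho_uT_{\delta_u}h\|\leq C\lambda^K.
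\end{equation}
In particular, $\|g_u\|\asymp1$.

Lemma~\ref{lem:perturb} for the empty word gives $\|G'_{z'}\|\leq CH(z)$. So the coherence of $(t',z')$ yields
\[
\sum_{|u|=K}p_u\bigl(\|G'_{z'u}\|-(G'_{z'u},h')\bigr)\leq C\eta H(z).
\]
For heavy $u$ we obtain $\|g_u\|-(g_u,h')\leq C\eta N^{2K}$, and hence $\bigl\|g_u-\|g_u\|h'\bigr\|\leq C\lambda^K$. By \eqref{eq:gu}, each of $T_{\delta_u}h$ and $T_{\delta_v}h$ is within $C\lambda^K$ of a multiple of $h'$ with coefficient $\asymp1$. Thus $\|T_{\delta_u-\delta_v}h-bh\|\leq C\lambda^K$ for some real $b$. The last inequality of Lemma~\ref{lem:band} finishes the proof.
\end{proof}

\section{Proof of H\"older continuity of the densities}\label{sec:proof}

We treat both parts of Theorem~\ref{thm:density} together, with $\iota=1$ in (a) and $\iota=0$ in (b). By Lemma~\ref{lem:fibre}, we can fix $\gamma>0$ for which \eqref{eq:super} and (F$_\iota$) hold. The main step is the following.

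\begin{prop}\label{prop:gain}
Let $t_0\in\TT$ and $\beta_0=\beta(t_0)$. There are $c>0$ and a set $U$, which is a neighbourhood of $t_0$ if $\iota=1$ and equals $\{t_0\}$ if $\iota=0$, such that for almost every $t\in U$ and all sufficiently large $\Lambda\in2^{\N}$,
\[
\sup_{z\,:\,|w|=\Lambda}|G_z(0)|\leq2\Lambda^{\kappa-1+\beta_0-c}.
\]
\end{prop}

When $\iota=0$, Lebesgue measure on $U$ is understood to be the point mass.

\subsection{Parameters and good states}
Let $c_1=1/(3\log\amin^{-1})$ and $c_2=2/\log\amax^{-1}$. We choose parameters in the following order.
\begin{itemize}
\item Fix $0<\eps<1/2$ with $\amin^{-10\eps}\leq e^{\gamma/4}$ and $12\eps\leq\gamma c_1$.
\item Fix $J\geq2N/\eps$ and unit vectors $e_1,\dots,e_J\in\R^{2N}$, any $2N$ of which are independent. By compactness there is $c_J>0$ such that every $g\in\R^{2N}$ satisfies $|\la g,e_l\ra|\geq c_J|g|$ for all but at most $2N-1$ indices $l$.
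\item We have $W_{\beta_0}(u,w)\leq\amin^{-(\sigma-\beta_0)|u|}W_\sigma(u,w)$ for $\sigma>\beta_0$. So by Lemma~\ref{lem:beta}(1), for all large $L$ and all $t$ near $t_0$,
\begin{equation}\label{eq:ZL}
Z_L(t,\beta_0)\leq e^{\eps\gamma L/8}.
\end{equation}
Fix such an $L$, large enough for \eqref{eq:forced} and \eqref{eq:count} below. Words of length $L$ are called \emph{blocks}.
\item Fix $R$, and then $K\geq(R+1)L$, as required in Lemma~\ref{lem:pin} and with $4N^{-K}c_2\leq\eps c_1$.
\item Let $c=\min\{\eps^2/11,\ \eps c_1\ell_0(K)/(3L)\}$.
\item Choose $U\subset\TT$ so that \eqref{eq:ZL}, and Lemma~\ref{lem:beta}(1) with $\sigma=\beta_0+c$, hold on $U$.
\end{itemize}
Constants $C$ remain independent of these parameters. Constants $C_*$ may depend on all of them, but not on $\Lambda$, which is always assumed to be sufficiently large.

Let $\VV(z)$ be the set of words $u$ which are heavy for $z$ and satisfy $u\sim z$. We call $(t,z)$ \emph{rich} if there are $u,v,u',v'\in\VV(z)$ with
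\begin{equation}\label{eq:rich}
|u\wedge v|<L,\qquad RL\leq|u'\wedge v'|<(R+1)L.
\end{equation}
Let $g'\in\R^{2N}$ be the gradient of the linear function $t\mapsto\la w/|w|,\pi_t(u'\jj)-\pi_t(v'\jj)\ra$. We call $(t,z)$ \emph{$l$-good} if it is coherent and rich and, in case $\iota=1$, the words can be chosen so that $|\la g',e_l\ra|\geq c_J|g'|$.

If $\iota=1$, we have the usual transversality bound
\begin{equation}\label{eq:trans}
|g'|\geq C^{-1}\alpha_1(u'\wedge v').
\end{equation}
To see this, cancel the common prefix, which replaces $w/|w|$ by a vector $\tilde w$ of norm $\asymp\alpha_1(u'\wedge v')$. Measure the gradient by the sum of the norms of its $N$ components in $\R^2$. The two distinct first letters contribute $2|\tilde w|$. All later letters together contribute at most $2|\tilde w|\amax/(1-\amax)$, which is smaller because $\amax<1/2$.

Let $z$ be a state with $\Lambda/2\leq|w|\leq2\Lambda$. A word $a=a_1\cdots a_m$ consisting of $m$ blocks is \emph{stopped} if $m$ is minimal with $|w_a|\leq\Lambda^\eps$. The stopped words partition $\Sigma$ and satisfy
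\begin{equation}\label{eq:stop}
\amin^L\Lambda^\eps\leq|w_a|\leq\Lambda^\eps,\qquad c_1\log\Lambda\leq mL\leq c_2\log\Lambda.
\end{equation}
Write $z_k=za_1\cdots a_k$. A stopped word $a$ is \emph{$l$-admissible} for $(t,z)$ if $a\sim z$ and $(t,z_k)$ is $l$-good for all but at most $5\eps m$ indices $k\in\{1,\dots,m\}$. Finally, $z$ is \emph{large} if $|G_z(0)|\geq\Lambda^{\kappa-1+\beta_0-c}$.

\subsection{A large state has many admissible words}

\begin{prop}\label{prop:many}
If $t\in U$ and $z$ is large, then
\[
\sum_{l=1}^J\ \sum_{a\text{ is }l\text{-admissible}}\frac{\nu([a])}{\alpha_1(a)}\geq C_*^{-1}\Lambda^{-2c}.
\]
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:band} and~\ref{lem:beta},
\begin{equation}\label{eq:large}
H(z)\geq C_*^{-1}\Lambda^{\kappa-1+\beta_0-c},\qquad M(z)\leq C_*\Lambda^{2c}H(z).
\end{equation}
Start a Markov chain at $z$ which moves from a state $\tilde z$ to $\tilde zi$ with probability $p_iH(\tilde zi)/H_1(\tilde z)$. Let $\PP$ be its law on $\Sigma$. For every word $a$ of positive probability,
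\begin{equation}\label{eq:chain}
\PP([a])=\frac{p_aH(za)}{H(z)}\exp\Bigl(-\sum_{j<|a|}\ell(z\,a|_j)\Bigr),
\end{equation}
where $a|_j$ consists of the first $j$ letters. For stopped $a$, Lemma~\ref{lem:beta} and \eqref{eq:HM} give $H(za)\leq C_*|w_a|^{\kappa-1+\beta_0}\Lambda^c$. Hence
\begin{equation}\label{eq:PW}
\PP([a])\leq C_*\Lambda^{2c}W_{\beta_0}(a,w)\leq C_*\Lambda^{2c}\nu([a])/\alpha_1(a).
\end{equation}
It therefore suffices to show that, with probability at least $1/2$, the stopped word is $l$-admissible for some $l$.

\emph{Step 1: the word stays near the line.} If $a\not\sim z$, then $|\Phi_z|\geq\amin^L\Lambda^\eps$ on $[a]$, by \eqref{eq:near} and \eqref{eq:stop}. By \eqref{eq:chain}, \eqref{eq:HM}, \eqref{eq:rec}, and Lemma~\ref{lem:beta}(1), this has probability at most $C_*\Lambda^{2c-\eps}=o(1)$.

\emph{Step 2: most states are coherent.} By \eqref{eq:chain} and \eqref{eq:large}, the probability that the total loss exceeds $3c\log\Lambda$ is at most
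\[
C\Lambda^{-3c}\sum_a\frac{p_aM(za)}{H(z)}=C\Lambda^{-3c}\frac{M(z)}{H(z)}=o(1).
\]
Otherwise, by Lemma~\ref{lem:loss}, at most $3c\log\Lambda/\ell_0\leq\eps m$ of the states $z_1,\dots,z_{m-1}$ fail to be coherent.

\emph{Step 3: most continuations are heavy.} Discard the indices $k$ with $kL+K>mL$. There are at most $\eps m$ of them. Given $z_k$, the probability that the next $K$ letters form a word of conditional probability less than $N^{-2K}$ is at most $N^{-K}$. By Markov's inequality and the choice of $K$, with probability at least $3/4$ this happens for at most $\eps m$ indices. Call the remaining indices \emph{regular}. If $a\sim z$ and $k$ is regular, then \eqref{eq:chain}, applied from $z_k$, shows that the next $K$ letters form a word of $\VV(z_k)$.

\emph{Step 4: most states are rich.} Let $a\sim z$, let $k$ be regular, and suppose that $z_k$ is not rich. Then one of the two pairs in \eqref{eq:rich} does not exist. In the first case, all words of $\VV(z_k)$ have the same first block, so $a_{k+1}$ is determined by the preceding blocks. In the second case, $a_{k+R+1}$ is determined by the preceding blocks.

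If this happens for more than $\eps m$ indices, then at least $\eps m/2$ blocks are determined by one of these two rules. There are at most $3^m$ ways to specify which rule, if any, applies to each block. Fix one, and sum $W_{\beta_0}(a,w)$ block by block. An undetermined block contributes a factor at most $Z_L(t,\beta_0)$. A determined block contributes at most $Ce^{-\gamma L}$, by \eqref{eq:super}. By \eqref{eq:ZL}, for $L$ large the total weight of such words with $m$ blocks is at most
\begin{equation}\label{eq:forced}
3^me^{\eps\gamma Lm/8}(Ce^{-\gamma L})^{\eps m/2}\leq e^{-\eps\gamma Lm/4}.
\end{equation}
By \eqref{eq:stop} and \eqref{eq:PW}, these words have probability at most $C_*\Lambda^{2c-\eps\gamma c_1/4}\leq C_*\Lambda^{2c-3\eps^2}=o(1)$.

We have shown that, with probability at least $3/4-o(1)$, we have $a\sim z$ and all but $4\eps m$ of the states $z_k$ are coherent and rich. Each of these is $l$-good for all but at most $2N-1$ indices $l$. Since $J\geq2N/\eps$, there is $l$ for which at most $\eps m$ of them are not $l$-good.
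\end{proof}

\subsection{Admissible words are rare}
We count from the end of the word backwards. Fix $l$ and a unit vector $\zeta\in\CC'$, with unit normal $\zeta^\perp$. Fix also $t^\perp\in e_l^\perp$ and real numbers $\xi$ and $y_0$. For $\theta=(\theta_1,\theta_2)\in\R^2$, put
\[
t(\theta)=t^\perp+\theta_1e_l,\qquad w(\theta)=\xi\zeta^\perp+\theta_2\zeta.
\]
If $\iota=0$, then the variables $t^\perp$ and $\theta_1$ are omitted throughout and $t(\theta)=t_0$. For a word $b$, let $z(b,\theta)$ be the unique pair $(w,y)$ with $z(b,\theta)b=(w(\theta),y_0)$ for the translation vector $t=t(\theta)$. Explicitly,
\begin{equation}\label{eq:back}
w=(A_b^*)^{-1}w(\theta),\qquad\Phi_{z(b,\theta)}(\ii)=\la w,\pi_t(\ii)-f_b(0)\ra-y_0.
\end{equation}
Let $E_0(b)$ be the set of $\theta$ for which $t(\theta)\in U$, $w\in\CC$, and $\amin^L\Lambda^\eps\leq|w(\theta)|\leq\Lambda^\eps$. Let $\DD(b)$ be the grid of half-open rectangles with sides $c_0\Lambda^{-\eps}\alpha_1(b)$ in the variable $\theta_1$ and $c_0\alpha_2(b)$ in the variable $\theta_2$. Here $c_0\in(0,1)$ is a small constant depending on the same data as $C$.

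\begin{lemma}\label{lem:pin}
If $R$ and then $K$ are large enough, then the following hold for all words $b$ and all $Q\in\DD(b)$.
\begin{itemize}
\item[(1)] For $\theta\in E_0(b)\cap Q$, the directions of the vectors $w$ in \eqref{eq:back} form a set of diameter at most $C_*\Lambda^{-\eps}$.
\item[(2)] The points $\theta\in E_0(b)\cap Q$ for which $(t(\theta),z(b,\theta))$ is $l$-good lie in a rectangle whose sides are $\amin^L$ times those of $Q$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\theta,\theta'\in E_0(b)\cap Q$, with corresponding pairs $(t,z)$ and $(t',z')$. Put
\[
x_1=(\theta_1'-\theta_1)|w|,\qquad w'-w=x_2\,n,
\]
where $n\in\CC'$ is the unit vector in the direction of $(A_b^*)^{-1}\zeta$, and $x_1=0$ if $\iota=0$. By \eqref{eq:cone},
\begin{equation}\label{eq:sizes}
\amin^L\Lambda^\eps/\alpha_1(b)\leq|w|\leq C\Lambda^\eps/\alpha_1(b),\qquad|x_2|\asymp|\theta_2'-\theta_2|/\alpha_2(b).
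\end{equation}
So $|x_1|+|x_2|\leq Cc_0$, which proves (1). By \eqref{eq:back}, both $\sup|\delta|$ and $\Lip\delta$ are at most $C(|x_1|+|x_2|)$. Hence the two pairs are close if $c_0$ is small and $\Lambda$ is large.

Now suppose that both pairs are $l$-good, and take $u,v,u',v'\in\VV(z)$ as in the definition. Let $d=\pi_t(u\jj)-\pi_t(v\jj)$, and let $g$ be the gradient of $\la w/|w|,d\ra$ with respect to $t$. Define $d'$ and $g'$ in the same way from $u'$ and $v'$. From \eqref{eq:back} and $|t'-t|\leq\Lambda^{-\eps}$, we get
\[
\delta_u-\delta_v=\la g,e_l\ra x_1+\la n,d\ra x_2+O(\Lambda^{-\eps}),
\]
and similarly for the second pair of words. Proposition~\ref{prop:rigid} therefore gives
\begin{equation}\label{eq:system}
|\la g,e_l\ra x_1+\la n,d\ra x_2|\leq C\lambda^K,\qquad|\la g',e_l\ra x_1+\la n,d'\ra x_2|\leq C\lambda^K.
\end{equation}

We estimate the coefficients. Clearly $|g|,|g'|,|d|,|d'|\leq C$. Since the four words belong to $\VV(z)$, \eqref{eq:near} shows that $|\la w,d\ra|$ and $|\la w,d'\ra|$ are at most $C\lambda^K|w|$. The SSC gives $|d|\geq\amin^L/C$. The angle between $w\in\CC$ and $n\in\CC'$ is bounded below, so for $K$ large,
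\begin{equation}\label{eq:first}
|\la n,d\ra|\geq\amin^L/C.
\end{equation}
Next, let $o=u'\wedge v'$ and write $d'=A_o(d_1+d_2)$, where $d_1\perp w_o$ and $d_2\parallel w_o$. Then $|d_1|\leq C$, and $|A_od_1|=|d_1||\det A_o||w|/|w_o|\leq C\alpha_2(o)$. Also $|d_2||w_o|=|\la w,d'\ra|$, so $|A_od_2|\leq C\lambda^K$. Thus, for $K$ large in terms of $R$ and $L$,
\begin{equation}\label{eq:second}
|\la n,d'\ra|\leq C\alpha_2(o)\leq C\lambda^{RL}\alpha_1(o).
\end{equation}

If $\iota=1$, then \eqref{eq:trans}, \eqref{eq:first}, and \eqref{eq:second} show that the determinant of the system \eqref{eq:system} has modulus at least
\[
\alpha_1(o)\bigl(C^{-1}c_J\amin^L-C\lambda^{RL}\bigr).
\]
For $R$ large, this is bounded below by a positive number depending on $J$, $L$, and $R$, but not on $K$. Hence $|x_1|+|x_2|\leq C(J,L,R)\lambda^K$. If $\iota=0$, the same bound follows from \eqref{eq:first} and the first inequality of \eqref{eq:system}. By \eqref{eq:sizes}, this proves (2) once $K$ is large.
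\end{proof}

\begin{prop}\label{prop:few}
For each $l$,
\[
\sum_a\frac{\nu([a])}{\alpha_1(a)}\Leb\{(t,z):t\in U\text{ and }a\text{ is }l\text{-admissible for }(t,z)\}\leq C_*\Lambda^{1-3\eps}.
\]
\end{prop}

\begin{proof}
Fix $m$ and a set $I\subset\{1,\dots,m\}$ of at most $5\eps m$ exceptional indices. Consider words $a$ with $m$ blocks for which $z_k$ is $l$-good whenever $k\notin I$. We change variables from $z$ to $za=(w(\theta),y_0)$. The Jacobian is $|\det A_a|$. Since $a\sim z$, both $|\xi|$ and $|y_0|$ are at most $C\Lambda^\eps$. For the moment, fix $t^\perp$, $\xi$, and $y_0$.

Let $0\leq k\leq m$, and let $b$ be a word with $m-k$ blocks. For $j>k$, let $b_j$ be its suffix with $m-j$ blocks. Let $E(b)$ be the set of $\theta\in E_0(b)$ such that $(t(\theta),z(b_j,\theta))$ is $l$-good for all $j>k$ with $j\notin I$. Let $\mathcal N(b)$ be the number of rectangles of $\DD(b)$ which meet $E(b)$, and put
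\[
Y_k=\sum_{|b|=(m-k)L}\nu([b])\,\alpha_1(b)^{\iota-1}\mathcal N(b).
\]
Then $Y_m\leq C\Lambda^{2\eps}$. A rectangle of $\DD(a)$ has measure at most $\alpha_1(a)^\iota\alpha_2(a)$, so
\begin{equation}\label{eq:Y0}
\sum_{|a|=mL}\frac{\nu([a])}{|\det A_a|}\Leb(E(a))\leq Y_0.
\end{equation}

We compare $Y_{k-1}$ with $Y_k$. Let $b$ have $m-k$ blocks, let $Q\in\DD(b)$, and let $u$ be a block. Then $E(ub)\subset E(b)$, and for $\theta\in E(ub)$ the vector $w$ of the state $z(b,\theta)$ lies in $A_u^*\CC$. By Lemma~\ref{lem:pin}(1), all the cones $A_u^*\CC$ with $E(ub)\cap Q\neq\emptyset$ meet one set of diameter $C_*\Lambda^{-\eps}$. There are only finitely many such cones and they are closed, so for $\Lambda$ large they have a common direction. Thus (F$_\iota$) gives
\[
\sum_{u\,:\,E(ub)\cap Q\neq\emptyset}\nu([u])\,\alpha_1(u)^{\iota-1}\leq Ce^{-\gamma L}.
\]
The sides in $\DD(ub)$ are at least $\amin^L$ times those in $\DD(b)$. So $E(ub)\cap Q$ meets at most $9\amin^{-2L}$ rectangles of $\DD(ub)$. If $k\notin I$, then it meets at most four, by Lemma~\ref{lem:pin}(2). Since $\nu([\cdot])$ and $\alpha_1$ are multiplicative up to a constant,
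\[
Y_{k-1}\leq Ce^{-\gamma L}Y_k\quad(k\notin I),\qquad Y_{k-1}\leq Ce^{-\gamma L}\amin^{-2L}Y_k\quad(k\in I).
\]
We iterate and sum over the at most $2^m$ sets $I$. For $L$ large, this gives
\begin{equation}\label{eq:count}
\sum_IY_0\leq C\Lambda^{2\eps}\bigl(2Ce^{-\gamma L}\amin^{-10\eps L}\bigr)^m\leq C\Lambda^{2\eps}e^{-\gamma Lm/2}.
\end{equation}

By \eqref{eq:stop}, we have $\alpha_1(a)^{-1}\leq C_*\Lambda^{1-\eps}$ and $mL\geq c_1\log\Lambda$. Integrating over $t^\perp$, $\xi$, and $y_0$ contributes a factor $C\Lambda^{2\eps}$. By \eqref{eq:Y0} and \eqref{eq:count}, the sum in the statement is at most $C_*\Lambda^{1+3\eps-\gamma c_1/2}\leq C_*\Lambda^{1-3\eps}$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:gain}]
Let $U_\Lambda$ be the set of $t\in U$ for which the asserted bound fails at $\Lambda$. For $t\in U_\Lambda$, take $z$ with $|w|=\Lambda$ and $|G_z(0)|>2\Lambda^{\kappa-1+\beta_0-c}$. Consider the states $z'$ within distance $\Lambda^{-3c}$ of the segment $\{(1+r)z:|r|\leq\Lambda^{-3c}\}$. For these,
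\[
\Phi_{z'}=(1+r)\Phi_z+O(\Lambda^{-3c}),\qquad\nu_{w'}=(1+O(\Lambda^{-3c}))\nu_w.
\]
Since $\psi$ is a Schwartz function,
\[
|G_{z'}(0)-G_z(0)|\leq C\Lambda^{-3c}M(z)\leq C_*\Lambda^{\kappa-1+\beta_0-2c}.
\]
So all these states are large. They form a subset of $\CC\times\R$ of volume at least $C_*^{-1}\Lambda^{1-9c}$.

Integrate Proposition~\ref{prop:many} over the large states and over $t\in U_\Lambda$, and compare with Proposition~\ref{prop:few}. We get
\[
\Leb(U_\Lambda)\leq C_*\Lambda^{11c-3\eps}\leq C_*\Lambda^{-2\eps}.
\]
The Borel-Cantelli lemma finishes the proof. If $\iota=0$, the estimate says that $U_\Lambda$ is empty for large $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
For a unit vector $w\in\CC$, let $\mu_w$ be the image of $\nu_w$ under $\la w,\pi_t(\cdot)\ra$, and let $\psi_j(x)=2^j\psi(2^jx)$. Then $\psi_j*\mu_w(y)=2^{j(1-\kappa)}G_{2^j(w,y)}(0)$. So for almost every $t$ in the set $U$ of Proposition~\ref{prop:gain},
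\begin{equation}\label{eq:LP}
\sup_{w,y}|\psi_j*\mu_w(y)|=O(2^{j(\beta(t_0)-c)})\qquad(j\geq0).
\end{equation}
Summing the Littlewood-Paley pieces up to frequency $1/r$ shows that every interval of length $r$ has $\mu_w$-measure $O(r^{1-\sigma})$, for each $\sigma>\max\{0,\beta(t_0)-c\}$. By Lemma~\ref{lem:beta}(2),
\begin{equation}\label{eq:improve}
\beta(t)\leq\max\{0,\beta(t_0)-c\}\quad\text{for almost every }t\in U.
\end{equation}

In case (b), we have $t=t_0$, so \eqref{eq:improve} forces $\beta(t_0)=0$. In case (a), it forces $\beta(t_0)=0$ at every point where the Borel function $\beta$ is approximately continuous, and hence almost everywhere. The set $\{\beta=0\}$ is covered by countably many of the neighbourhoods $U$ of its own points. Therefore, for every $t\in\TT$ in case (b), and for almost every $t\in\TT$ in case (a), there is $c>0$ such that the left-hand side of \eqref{eq:LP} is $O(2^{-jc})$.

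The function $(w,y)\mapsto\psi_j*\mu_w(y)$ has Lipschitz constant $O(4^j)$, and the low-frequency part of $\mu_w$ is bounded and Lipschitz in $(w,y)$. Thus the Littlewood-Paley series of $\mu_w$ converges uniformly to a bounded H\"older continuous function $D(w,y)$, which is the density of $\mu_w$.
\end{proof}

\end{document}
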